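\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{define}{Definition}[section]
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\T}{\mathbb{T}^{2}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\allowdisplaybreaks

\begin{document}
\title[2D Zakharov system forced by space-time white noise]{Global well-posedness of the two-dimensional Zakharov system forced by space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

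\begin{abstract}
We consider the Zakharov system on the two-dimensional torus with space-time white noise in the ion momentum equation and spatial white noise in the ion initial data. The ion density is then a full derivative below the range of the deterministic local theory, and the solution is too rough for the Hamiltonian to be used. We prove that the renormalized system is pathwise globally well-posed whenever the Schr\"odinger mass is below that of the ground state, which is the sharp threshold in the absence of noise. For arbitrary mass we obtain a unique maximal solution, which can blow up only by concentrating the ground state mass. No invariant measure is used. Instead, we show that the energy of frequency-truncated solutions grows more slowly than any power of the cutoff, and that each truncated solution is shadowed by one with half the cutoff.
\end{abstract}

\maketitle

\section{Introduction}

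\subsection{Motivation from physics and mathematics}
The system introduced by Zakharov \cite{Z72} couples the envelope of the Langmuir oscillations of a plasma to its ion sound waves. Its best known feature is collapse: the electric field digs a well in the ion density, becomes trapped in it, and concentrates. In the two-dimensional (2D) case, finite energy solutions can collapse only if the mass of the field exceeds that of a ground state \cite{GM94,KM13}.

At positive temperature the ion density has wells of its own at every scale. Herr, R\"ockner, Spitz, and Zhang \cite{HRSZ23} proposed to model thermal fluctuations by an additive noise in the wave equation, and developed a solution theory for noise that is regular in space. However, equipartition of the acoustic energy makes the ion density a spatial white noise, and the force that maintains this state against friction is a space-time white noise (STWN). This raises two questions. Can the 2D system be solved with such a noise, and can the noise cause collapse below the deterministic threshold? We show that it can be solved and that no such collapse occurs.

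\subsection{Main equations}
Let $\T\triangleq(\mathbb{R}/2\pi\mathbb{Z})^{2}$. We denote the Sobolev and H\"older--Besov spaces on $\T$ by $H^{s}$ and $\mathcal{C}^{s}\triangleq B^{s}_{\infty,\infty}$, the Fourier projection onto $\{|k|\le N\}$ by $\Pi_{N}$, and the removal of the mean by $\mathbb{P}_{\neq0}$. The operator $\Delta^{-1}$ annihilates constants. For a space $\mathcal{Y}$ we write $C_{t}\mathcal{Y}\triangleq C([0,t];\mathcal{Y})$, and similarly for $C^{1}_{t}$ and $C^{1/4}_{t}$.

On a probability space $(\Omega,\mathcal{F},\mathbb{P})$, let $\xi$ be an $\mathbb{R}^{2}$-valued STWN and $\zeta$ an independent $\mathbb{R}^{3}$-valued spatial white noise. Fix any $\gamma,\sigma,\theta\ge0$. The unknowns are the $\mathbb{C}$-valued envelope $u$, the $\mathbb{R}$-valued ion density fluctuation $n$, and the $\mathbb{R}^{2}$-valued ion velocity $V$:
\begin{subequations}\label{Z}
\begin{align}
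&i\partial_{t}u+\Delta u=nu,\label{Za}\\
&\partial_{t}n+\dv V=0,\qquad\partial_{t}V+\gamma V+\nabla n=-\nabla|u|^{2}+\sigma\xi,\\
&u(0)=u^{\mathrm{in}},\qquad(n,V)(0)=w^{\mathrm{in}}+\theta\,\mathbb{P}_{\neq0}\zeta.
\end{align}
\end{subequations}
Eliminating $V$ gives $\partial_{t}^{2}n+\gamma\partial_{t}n-\Delta n=\Delta|u|^{2}-\sigma\dv\xi$. Thermal equilibrium of the sound waves corresponds to $\sigma^{2}=2\gamma\theta^{2}$. This includes the Hamiltonian system $\gamma=\sigma=0$ with white noise data.

Let $Q$ be the positive radial $H^{1}(\mathbb{R}^{2})$ solution of $\Delta Q-Q+Q^{3}=0$. We write $\|Q\|$ for its $L^{2}(\mathbb{R}^{2})$-norm.

\subsection{Previous works}
We first recall the origin of the threshold $\|Q\|$.

\begin{remark}\label{rem:energy}
For smooth solutions with $\sigma=\theta=0$, the norm $\|u\|_{L^{2}}$ is conserved and
\[
\frac{d}{dt}\int_{\T}|\nabla u|^{2}+n|u|^{2}=\int_{\T}V\cdot\nabla|u|^{2},\qquad
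\frac{d}{dt}\int_{\T}\frac{n^{2}+|V|^{2}}{2}=-\int_{\T}V\cdot\nabla|u|^{2}-\gamma\|V\|_{L^{2}}^{2}.
\]
The coupling terms cancel in the sum. By the sharp Gagliardo--Nirenberg inequality \cite{W83}, the resulting Hamiltonian controls the $H^{1}\times L^{2}$-norm of $(u,(n,V))$ when $\|u\|_{L^{2}}<\|Q\|$.
\end{remark}

For the deterministic local theory on $\mathbb{R}^{2}$ we refer to \cite{BC96,GTV97,BHHT09}. On $\T$, Kishimoto \cite{K13a} proved local well-posedness for $(u,n)\in H^{s}\times H^{l}$ with $0\le s-l\le1$ and $2s\ge l+1\ge1$, and showed that the solution map is not $C^{2}$ if $l<0$. Kishimoto and Maeda \cite{KM13} proved global existence in the energy space for $\|u^{\mathrm{in}}\|_{L^{2}}\le\|Q\|$ and constructed blow-up solutions with mass arbitrarily close to this threshold. Below the threshold, global well-posedness on $\T$ with $l=0$ was extended to $s>\frac{9}{14}$ by Kishimoto \cite{K13b}, and recently to $s>\frac12$ by Wang \cite{W26}.

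The stochastic system has been studied in dimension one \cite{T15,BBD24} and in dimensions three and higher \cite{HRSZ23,HRSZ24,SZZ26}, in regimes that need no renormalization. In dimension one, Bourgain \cite{B94} treated white noise ion data by means of an invariant Gibbs measure. In the 2D case this measure is not normalizable \cite{OST24}. Seong \cite{S21} constructed invariant Gibbs dynamics on $\T$ after weakening the coupling $\Delta|u|^{2}$ to one of order less than $\frac23$. To our knowledge, even local well-posedness of \eqref{Z} with $(\sigma,\theta)\neq(0,0)$ has not been established.

Equation \eqref{Za} is also related to the Schr\"odinger equation with a \emph{static} white noise potential, which was solved by Debussche and Weber \cite{DW18} through the exponential transform of Hairer and Labb\'e \cite{HL15} (see also \cite{TV20,Z19}). In that problem a renormalized energy is conserved. To see what changes here, let $(X,U)$ solve
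\begin{equation}\label{X}
\partial_{t}X+\dv U=0,\qquad\partial_{t}U+\gamma U+\nabla X=\sigma\xi,\qquad(X,U)(0)=\theta\,\mathbb{P}_{\neq0}\zeta,
\end{equation}
and put $w=(m,y)\triangleq(n-X,V-U)$. Since $X\in\mathcal{C}^{-1-}$, one expects $u\in H^{1-}$ and $w\in H^{0-}$ at best, so both components miss the energy space. Moreover, the potential moves and does work at the rate $\int\partial_{t}X|u|^{2}$, where $\partial_{t}X\in\mathcal{C}^{-2-}$. If $u$ is concentrated at scale $M^{-1}$, this rate is of order $M^{2}$ up to a logarithm, just like the kinetic energy. Logarithmically borderline energy estimates have led to global results for the 2D cubic wave equation \cite{GKOT22} and the 2D Navier--Stokes equations \cite{HR24}. In \eqref{Z} there is neither a defocusing term nor parabolic smoothing, and the coupling loses a derivative.

\section{Statement of main results and new ideas}

Fix $\kappa\triangleq10^{-3}$. For $N\in\{1,2,4,\dots\}$ define
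\begin{equation}\label{YZ}
Y_{N}\triangleq\Pi_{N}\Delta^{-1}X,\qquad c_{N}(t)\triangleq\mathbb{E}|\nabla Y_{N}(t,0)|^{2},\qquad Z_{N}\triangleq|\nabla Y_{N}|^{2}-c_{N}.
\end{equation}
In thermal equilibrium $c_{N}=\frac{\theta^{2}}{2\pi}\log N+O(1)$. Truncating both noises by $\Pi_{N}$ and adding $c_{N}$ to the potential, which only rotates the phase of $u$, we obtain
\begin{subequations}\label{ZN}
\begin{align}
&i\partial_{t}u+\Delta u=(\Delta Y_{N}+c_{N}+m)u,\label{ZNa}\\
&\partial_{t}m+\dv y=0,\qquad\partial_{t}y+\gamma y+\nabla m=-\nabla|u|^{2}.
\end{align}
\end{subequations}
In the variable $e^{Y_{N}}u$, this system takes a form that survives the limit $N\to\infty$; see \eqref{gauge}.

\begin{define}\label{def:sol}
A \emph{driver} on $[0,T]$ is a pair $\bY=(Y,Z)$ of real distributions such that $Y(t)$ has mean zero and
\[
\|\bY\|\triangleq\|(\nabla Y,\partial_{t}Y,Z)\|_{C_{T}\mathcal{C}^{-\kappa}\cap C_{T}^{1/4}\mathcal{C}^{-1/4-\kappa}}<\infty.
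\]
Let $t\le T$ and $F\in C_{t}H^{-1/2}$. A \emph{solution on $[0,t]$ with driver $\bY$ and force $F$} is a pair $(u,w)\in C_{t}(H^{1-2\kappa}\times H^{-\kappa})$ such that $\phi\triangleq e^{Y}u$ and $w=(m,y)$ satisfy, in the sense of distributions,
\begin{subequations}\label{S}
\begin{align}
&i\partial_{t}\phi+\Delta\phi=2\dv(\phi\nabla Y)+q\phi,\qquad q\triangleq i\partial_{t}Y-Z+m,\label{Sa}\\
&\partial_{t}m+\dv y=0,\qquad\partial_{t}y+\gamma y+\nabla m=-\nabla|u|^{2}+F.\label{Sb}
\end{align}
\end{subequations}
\end{define}

All products in \eqref{S} are classical by Lemma \ref{lem:prod}. System \eqref{ZN} is equivalent to \eqref{S} with driver $\bY_{N}\triangleq(Y_{N},Z_{N})$ and $F=0$. By Proposition \ref{prop:noise}, $\bY_{N}$ converges almost surely to a driver $\bY_{\infty}$ on every $[0,T]$. A \emph{solution of the renormalized system \eqref{Z}} means a solution with driver $\bY_{\infty}$ and $F=0$; the ion variables are then $(n,V)=(X,U)+w$.

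We take data in the Fr\'echet space
\[
\cX\triangleq\bigcap_{\delta>0}H^{1-\delta}(\T;\mathbb{C})\times H^{-\delta}(\T;\mathbb{R}^{3}),
\]
which contains the energy space. We measure concentration by
\[
\fM_{r}(u)\triangleq\sup_{x\in\T}\Big(\int_{|x'-x|\le r}|u(x')|^{2}dx'\Big)^{1/2}.
\]

\begin{theorem}\label{thm1}
There is a null set $\mathcal{N}\subset\Omega$ such that the following holds for all $\omega\notin\mathcal{N}$ and all $(u^{\mathrm{in}},w^{\mathrm{in}})\in\cX$.
\begin{enumerate}
\item There are $T^{\max}\in(0,\infty]$ and a solution $(u,w)\in C([0,T^{\max});\cX)$ of the renormalized system \eqref{Z} with these data. It conserves $\|u\|_{L^{2}}$. Every solution on an interval $[0,t]$ with the same data is a restriction of it.
\item If $T^{\max}<\infty$, then $\limsup_{t\nearrow T^{\max}}\fM_{r}(u(t))\ge\|Q\|$ for every $r>0$.
\item In particular, $T^{\max}=\infty$ whenever $\|u^{\mathrm{in}}\|_{L^{2}}<\|Q\|$.
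\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm2}
Let $\omega\notin\mathcal{N}$.
\begin{enumerate}
\item Let $(u^{\mathrm{in}},w^{\mathrm{in}})\in\cX$ and $T<T^{\max}$. For all large dyadic $N$, system \eqref{ZN} has a unique solution in $C_{T}\cX$ with these data. As $N\to\infty$, it converges in $C_{T}\cX$ to the solution of Theorem \ref{thm1}.
\item For every $T>0$, the solution map is continuous from the set $\{(u^{\mathrm{in}},w^{\mathrm{in}})\in\cX:\|u^{\mathrm{in}}\|_{L^{2}}<\|Q\|\}$ to $C_{T}\cX$.
\end{enumerate}
\end{theorem}

\begin{remark}
Neither the noise nor $w^{\mathrm{in}}$ is assumed small. The data need not be prepared according to the noise, and they may depend on $\omega$ arbitrarily. Since $\gamma=\sigma=\theta=0$ is allowed, the constant $\|Q\|$ in Theorem \ref{thm1} cannot be increased, by \cite{KM13}. We do not decide global existence when $\|u^{\mathrm{in}}\|_{L^{2}}=\|Q\|$, and we do not construct blow-up solutions in the presence of noise.
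\end{remark}

\begin{remark}
We describe the main ideas and their relation to earlier work.
\begin{enumerate}
\item We cancel the worst part of $\int\partial_{t}X|u|^{2}$ by adding a paraproduct to the Hamiltonian. Paraproduct corrections are used in the energy estimate of Hairer and Rosati \cite{HR24}, and normal forms for the Zakharov system in \cite{GN14}. With cutoff $N$, our corrected energy grows at rate $\sqrt{\log N}$, apart from one nonlinear term which is harmless once $\|u\|_{L^{4}}$ is bounded (Proposition \ref{prop:energy}). This leads to a bound $N^{o(1)}$.
\item The main new step turns this divergent bound into a uniform one. Given a truncated solution with cutoff $2N$, we construct one with cutoff $N$ and exactly the same low ion modes, at the price of a small force. The two stay polynomially close, with no Gronwall factor. Repeating this down to a fixed cutoff and summing the differences gives bounds in $\cX$ (Proposition \ref{prop:shadow}). This replaces the iteration of a local theory used in the high-low method \cite{B98} and in \cite{GKOT22}. Determining modes go back to Foias and Prodi \cite{FP67}, and the insertion of the low modes of one solution into another is used in data assimilation \cite{OT03}.
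\item To compare solutions we need a gain at high frequencies. It comes from the fact, exploited in \cite{BHHT09,K13a}, that resonant Schr\"odinger frequencies lie in a common annulus of width $O(1)$. We prove a version that requires only a modulus of continuity in time at each frequency (Proposition \ref{prop:tri}), and we show that \eqref{Sa} provides this modulus despite its rough coefficients (Proposition \ref{prop:struct}).
\end{enumerate}
\end{remark}

Section \ref{sec:prelim} collects the tools. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec:4} and \ref{sec:5} by deterministic arguments. The Gaussian estimates and the proofs of two lemmas are in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and assumptions}
The letters $K,L,M,N,\Lambda$ denote elements of $\{1,2,4,\dots\}$, and sums over them are dyadic. We set
\[
\cL\triangleq i\partial_{t}+\Delta,\qquad\ell=\ell_{N}\triangleq\log(eN).
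\]
Let $\chi$ be smooth and radial, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. Let $S_{M}$ be the Fourier multiplier $\chi(k/M)$, with the convention that it is zero when the index is less than $1$, and let $P_{M}\triangleq S_{M}-S_{M/2}$.

If $Y\in C^{1}_{t}C^{\infty}$, the product rule shows that the following equations are equivalent:
\begin{subequations}\label{gauge}
\begin{align}
\cL\phi&=2\dv(\phi\nabla Y)+q\phi+h,\\
\cL(e^{-Y}\phi)&=(\Delta Y+|\nabla Y|^{2}+q-i\partial_{t}Y)e^{-Y}\phi+e^{-Y}h,\label{gaugeb}\\
\cL(e^{-2Y}\phi)&=(-2\nabla Y\cdot\nabla+q-2i\partial_{t}Y)(e^{-2Y}\phi)+e^{-2Y}h.\label{gaugec}
\end{align}
\end{subequations}
The next definition lists all that we use about the noise.

\begin{define}\label{def:adm}
Let $T>0$ and $A\ge1$. Consider a sequence $(Y_{N},c_{N})_{N}$, where $Y_{N}=\Pi_{N}Y_{N}$ is real, has mean zero and is $C^{1}$ in time on $[0,T+1]$, and $c_{N}\in C_{T}\mathbb{R}$. Put $Z_{N}\triangleq|\nabla Y_{N}|^{2}-c_{N}$ and $\bY_{N}\triangleq(Y_{N},Z_{N})$. The sequence is \emph{$A$-admissible} if, for all $M\le N$, $t\in[0,T]$ and $0\le s\le M^{-2}$,
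\begin{subequations}\label{H}
\begin{align}
&\|\bY_{N}\|\le A,\qquad\|\bY_{2N}-\bY_{N}\|\le AN^{-\kappa/4},\label{H1}\\
&\|P_{M}(\nabla Y_{N},\partial_{t}Y_{N})(t)\|_{L^{\infty}}+M\|P_{M}(\partial_{t}Y_{N}(t+s)-\partial_{t}Y_{N}(t))\|_{L^{\infty}}\le A\ell_{N}^{1/2},\label{H2}\\
&|c_{N}(t)|+\big\|\nabla\Delta^{-1}\partial_{t}|\nabla Y_{N}|^{2}(t)\big\|_{L^{\infty}}\le A\ell_{N}^{2}.\label{H3}
\end{align}
\end{subequations}
\end{define}

If a sequence is $A$-admissible, so is the stopped sequence $(Y_{N\wedge L},c_{N\wedge L})_{N}$ for every $L$.

\begin{proposition}\label{prop:noise}
There is a null set $\mathcal{N}$ such that, for all $\omega\notin\mathcal{N}$ and $T>0$, the sequence \eqref{YZ} is $A$-admissible for some $A=A(\omega,T)$.
\end{proposition}

From now on $T$ and $A$ are fixed, and all drivers satisfy $\|\bY\|\le A$. Implicit constants may depend on $T$, $A$ and $\gamma$. In particular $e^{\pm Y}$ and $e^{\pm2Y}$ are bounded in $C_{T}\mathcal{C}^{1-\kappa}$, and in that space they are Lipschitz functions of $\bY$.

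\subsection{Product, commutator, and spectral cluster estimates}
The following product rules are standard; see \cite[Chapter 2]{BCD11}.

\begin{lemma}\label{lem:prod}
Let $|s|<1-\kappa$, and let $s_{1},s_{2}<1$ satisfy $s_{1}+s_{2}>0$. Then multiplication is bounded
\[
H^{s}\times\mathcal{C}^{1-\kappa}\to H^{s},\qquad H^{1/2}\times\mathcal{C}^{-\kappa}\to H^{-2\kappa},\qquad H^{s_{1}}\times H^{s_{2}}\to H^{s_{1}+s_{2}-1}.
\]
\end{lemma}

\begin{lemma}[Sogge \cite{S88}, with dimension $2$ and exponent $4$]\label{lem:sogge}
If $j\ge0$ and $\hat f$ is supported in $\{j\le|k|<j+1\}$, then $\|f\|_{L^{4}(\T)}\lesssim(1+j)^{1/8}\|f\|_{L^{2}(\T)}$.
\end{lemma}

The next two lemmas are proved in the Appendix. The first is a variant of the commutator estimate of \cite{CET94}.

\begin{lemma}\label{lem:comm}
The commutator $C_{\Lambda}(\phi,a)\triangleq S_{\Lambda}(\phi a)-S_{\Lambda}\phi\,S_{\Lambda}a$ satisfies
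\begin{align*}
\|C_{\Lambda}(\phi,a)\|_{L^{2}}&\lesssim\Lambda^{-1+3\kappa}\|\phi\|_{H^{1-2\kappa}}\sup_{K}K^{-\kappa}\|P_{K}a\|_{L^{\infty}},\\
\|C_{\Lambda}(\phi,a)\|_{L^{1}}&\lesssim\Lambda^{-1+3\kappa}\|\phi\|_{H^{1-2\kappa}}\sup_{K}K^{-\kappa}\|P_{K}a\|_{L^{2}}.
\end{align*}
\end{lemma}

\begin{lemma}\label{lem:coer}
Let $r\in(0,1]$ and $\beta_{*}<\|Q\|$. There are $c,C>0$ such that, for all real $m\in L^{2}$ and all $u\in H^{1}$ with $\fM_{r}(u)\le\beta_{*}$,
\[
\int_{\T}|\nabla u|^{2}+m|u|^{2}+\tfrac12m^{2}\ge c\big(\|\nabla u\|_{L^{2}}^{2}+\|m\|_{L^{2}}^{2}\big)-C\|u\|_{L^{2}}^{4}.
\]
\end{lemma}

\section{Proof of Theorem \ref{thm1}}\label{sec:4}

We first compare two solutions (Propositions \ref{prop:tri}--\ref{prop:diff}). We then bound truncated solutions (Propositions \ref{prop:energy}--\ref{prop:unif}), and finally pass to the limit.

Let $0<t\le T$. For $g\in C_{t}L^{2}$ define
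\begin{align*}
\operatorname{osc}_{M}(g)&\triangleq\sup\big\{\|\Pi_{M}(e^{-is\Delta}g(s)-e^{-is'\Delta}g(s'))\|_{L^{2}}:s,s'\in[0,t],\ |s-s'|\le M^{-2}\big\},\\
\tn{g}&\triangleq\|g\|_{C_{t}L^{2}}+\sup_{M}M^{1-2\kappa}\operatorname{osc}_{M}(g).
\end{align*}

\begin{proposition}\label{prop:tri}
Let $f,g\in C_{t}H^{1-2\kappa}$, and let $a\in C_{t}H^{-1/2}\cap C_{t}^{1}H^{-3/2}$ satisfy $\Pi_{K}a=0$. Suppose that for some $\Gamma>0$ and every $\Lambda$ there is $f^{\Lambda}\in C^{1}_{t}H^{2}$ with
\begin{equation}\label{approx}
\Lambda\|f-f^{\Lambda}\|_{C_{t}L^{2}}+\|f^{\Lambda}\|_{C_{t}H^{1}}+\|\cL f^{\Lambda}\|_{C_{t}L^{2}}\le\Gamma\Lambda^{3\kappa}.
\end{equation}
Then
\[
\Big|\int_{0}^{t}\!\!\int_{\T}af\bar g\Big|\lesssim K^{-1/8}\,\Gamma\,\tn{g}\,\big(\|a\|_{C_{t}H^{-1/2}}+\|\partial_{t}a\|_{C_{t}H^{-3/2}}\big).
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:tri}]
Normalize the last three factors to be $1$. Then
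\begin{equation}\label{abound}
\|\Pi_{2M}a\|_{L^{2}}+M^{-1}\|\Pi_{2M}\partial_{t}a\|_{L^{2}}\lesssim M^{1/2}.
\end{equation}
Let $\mathcal{A}_{M}\triangleq\{(k,k'):M/2<\max(|k|,|k'|)\le M\}$. By Lemma \ref{lem:prod}, $\Pi_{M}f\,\overline{\Pi_{M}g}\to f\bar g$ in $C_{t}H^{1/2}$. As $\Pi_{K}a=0$, the integral is therefore a constant multiple of $\sum_{M>K/2}I_{M}(f,g)$, where
\[
I_{M}(f,g)\triangleq\int_{0}^{t}\sum_{\mathcal{A}_{M}}\hat a(k-k')\hat f(k')\overline{\hat g(k)}\,ds.
\]
It suffices to prove $|I_{M}(f,g)|\lesssim M^{-1/8}$.

\emph{Step 1: a fixed-time estimate.} For any three functions on $\T$ put
\[
\Sigma(a,f,g)\triangleq\sum_{\mathcal{A}_{M}}\frac{|\hat a(k-k')||\hat f(k')||\hat g(k)|}{1+\big||k|-|k'|\big|}.
\]
We claim that
\begin{equation}\label{Sigma}
\Sigma(a,f,g)\lesssim M^{1/4}\ell_{M}\|\Pi_{2M}a\|_{L^{2}}\min\{\|f\|_{L^{2}},M^{-1}\|f\|_{H^{1}}\}\|g\|_{L^{2}}.
\end{equation}
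For integers $0\le j\le M$, let $f_{j}$ have Fourier coefficients $|\hat f(k)|1_{\{j\le|k|<j+1\}}$, and define $g_{j}$ in the same way. Plancherel's theorem and H\"older's inequality give
\[
\Sigma(a,f,g)\lesssim\|\Pi_{2M}a\|_{L^{2}}\sum_{j,j'\le M}\frac{\|f_{j'}\|_{L^{4}}\|g_{j}\|_{L^{4}}}{1+|j-j'|}.
\]
Lemma \ref{lem:sogge} and Young's convolution inequality yield the bound with $\|f\|_{L^{2}}$. This implies the bound with $M^{-1}\|f\|_{H^{1}}$ for the part of the sum where $|k'|\ge M/4$. In the remaining part the denominator is at least $M/4$, and we use
\begin{equation}\label{l1}
\sum_{|k'|\le M}|\hat f(k')|\lesssim\min\{M\|f\|_{L^{2}},\ell_{M}\|f\|_{H^{1}}\}
\end{equation}
together with the Cauchy--Schwarz inequality in $k$. This proves \eqref{Sigma}.

\emph{Step 2: regularization.} Let $f_{*}\triangleq f^{\Lambda}$ with $\Lambda=M^{2}$. Extend $G(s)\triangleq e^{-is\Delta}\Pi_{M}g(s)$ by $G(t)$ for $s>t$, and let
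\[
g_{*}(s)\triangleq e^{is\Delta}M^{2}\int_{s}^{s+M^{-2}}G(s')\,ds'.
\]
Uniformly on $[0,t]$ we have
\begin{align*}
&\|f-f_{*}\|_{L^{2}}\le M^{-2+6\kappa},&&\|f_{*}\|_{H^{1}}+\|\cL f_{*}\|_{L^{2}}\le M^{6\kappa},\\
&\|\Pi_{M}g-g_{*}\|_{L^{2}}\le M^{-1+2\kappa},&&\|g_{*}\|_{L^{2}}\le1,\qquad\|\cL g_{*}\|_{L^{2}}\le M^{1+2\kappa}.
\end{align*}
By \eqref{abound} and \eqref{l1}, it follows that $|I_{M}(f,g)-I_{M}(f_{*},g_{*})|\lesssim M^{-1/2+8\kappa}\ell_{M}$.

\emph{Step 3: integration by parts.} We have
\[
(|k|^{2}-|k'|^{2})\hat f_{*}(k')\overline{\hat g_{*}(k)}=-i\partial_{t}\big(\hat f_{*}(k')\overline{\hat g_{*}(k)}\big)+\widehat{\cL f_{*}}(k')\overline{\hat g_{*}(k)}-\hat f_{*}(k')\overline{\widehat{\cL g_{*}}(k)}.
\]
Where $||k|-|k'||\ge1$ in $\mathcal{A}_{M}$, the factor on the left has modulus at least $\frac{M}{4}(1+||k|-|k'||)$. There we divide by it and integrate by parts in time. The other terms are bounded directly by $\Sigma(a,f_{*},g_{*})$. Hence
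\begin{align*}
|I_{M}(f_{*},g_{*})|\lesssim\sup_{[0,t]}\Big[\Sigma(a,f_{*},g_{*})+\frac{\Sigma(\partial_{t}a,f_{*},g_{*})+\Sigma(a,\cL f_{*},g_{*})+\Sigma(a,f_{*},\cL g_{*})}{M}\Big].
\end{align*}
By \eqref{abound}, \eqref{Sigma} and Step 2, each term is $O(M^{-1/4+8\kappa}\ell_{M})$, and thus $O(M^{-1/8})$.
\end{proof}

The next proposition verifies the hypotheses on $f$ and $g$.

\begin{proposition}\label{prop:struct}
Let $(u,w)$ be a solution on $[0,t]$ with driver $\bY$ and any force. Suppose that
\begin{equation}\label{R}
1+\|u\|_{C_{t}H^{1-2\kappa}}+\|w\|_{C_{t}H^{-\kappa}}\le R.
\end{equation}
\begin{enumerate}
\item Write $(\phi^{\Lambda},Y^{\Lambda},q^{\Lambda})\triangleq S_{\Lambda}(\phi,Y,q)$. Then
\begin{equation}\label{moll}
\cL\phi^{\Lambda}=2\dv(\phi^{\Lambda}\nabla Y^{\Lambda})+q^{\Lambda}\phi^{\Lambda}+\varepsilon^{\Lambda},\qquad\|\varepsilon^{\Lambda}\|_{C_{t}H^{-1}}\lesssim R^{2}\Lambda^{-1+4\kappa}.
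\end{equation}
Moreover, $v\triangleq e^{-2Y}\phi$ and $v^{\Lambda}\triangleq e^{-2Y^{\Lambda}}\phi^{\Lambda}$ satisfy \eqref{approx} with $\Gamma\lesssim R^{2}$.
\item Let $\cB g\triangleq2\dv(g\nabla Y)+qg$. If $g\in C_{t}H^{1-2\kappa}$ solves $\cL g=\cB g+h$ with $h\in C_{t}H^{-1-2\kappa}$, then
\[
\tn{g}\lesssim R^{2}\|g\|_{C_{t}L^{2}}+\|h\|_{C_{t}H^{-1-2\kappa}}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:struct}]
(1) The error is $\varepsilon^{\Lambda}=2\dv C_{\Lambda}(\phi,\nabla Y)+C_{\Lambda}(\phi,q)$, and its frequencies are at most $4\Lambda$. At such frequencies $\|\cdot\|_{L^{2}}\lesssim\Lambda\|\cdot\|_{L^{1}}$ and $\|\cdot\|_{H^{-1}}\lesssim\Lambda^{\kappa}\|\cdot\|_{L^{1}}$. Lemma \ref{lem:comm} therefore gives \eqref{moll}, as well as $\|\varepsilon^{\Lambda}\|_{L^{2}}\lesssim R^{2}\Lambda^{3\kappa}$.

We also have $\|\nabla Y^{\Lambda}\|_{L^{\infty}}+\Lambda\|Y-Y^{\Lambda}\|_{L^{\infty}}\lesssim\Lambda^{\kappa}$. With Bernstein's inequality this gives
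\[
\Lambda\|v-v^{\Lambda}\|_{L^{2}}+\|v^{\Lambda}\|_{H^{1}}+\|v^{\Lambda}\|_{L^{\infty}}\lesssim R\Lambda^{2\kappa}.
\]
Since $\|q^{\Lambda}-2i\partial_{t}Y^{\Lambda}\|_{L^{2}}\lesssim R\Lambda^{\kappa}$, identity \eqref{gaugec} yields $\|\cL v^{\Lambda}\|_{L^{2}}\lesssim R^{2}\Lambda^{3\kappa}$.

(2) By Duhamel's formula,
\begin{equation}\label{duh}
\operatorname{osc}_{M}(g)=\sup_{I}\Big\|\int_{I}e^{-is\Delta}\Pi_{M}(\cB g+h)\,ds\Big\|_{L^{2}},
\end{equation}
where $I$ ranges over subintervals of $[0,t]$ of length at most $M^{-2}$. Since $\cB g+h\in C_{t}H^{-1-2\kappa}$ by Lemma \ref{lem:prod}, we already know that $\tn{g}<\infty$.

For $K\ge M$ set $\mathcal{O}_{K}(s)\triangleq e^{-is\Delta}\Pi_{M}\cB(s)\Pi_{K}$. Only $S_{2K}\nabla Y$ and $S_{2K}q$ enter this operator, and $\|\Pi_{M}\|_{L^{1}\to L^{2}}\lesssim M$. From $\partial_{t}m=-\dv y$ we get
\[
\|S_{2K}(m(s)-m(s'))\|_{L^{2}}\lesssim RK^{\kappa}\min\{1,K|s-s'|\}.
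\]
Together with $\|\bY\|\le A$, these facts give the following bounds in the operator norm on $L^{2}$:
\begin{equation}\label{op}
\begin{aligned}
\|\mathcal{O}_{K}(s)\|&\lesssim RMK^{\kappa},\\
\|\mathcal{O}_{K}(s)-\mathcal{O}_{K}(s')\|&\lesssim RMK^{\kappa}\big(M^{2}|s-s'|+(K|s-s'|)^{1/4}\big).
\end{aligned}
\end{equation}
Let $K_{0}$ be a dyadic number to be chosen, and decompose
\[
g=\Pi_{K_{0}M^{2}}g+\sum_{K>K_{0}M^{2}}g_{K},\qquad g_{K}\triangleq(\Pi_{K}-\Pi_{K/2})g.
\]
The first piece and $h$ contribute to \eqref{duh} at most a constant times
\[
M^{-1+2\kappa}\big(RK_{0}^{\kappa}\|g\|_{C_{t}L^{2}}+\|h\|_{C_{t}H^{-1-2\kappa}}\big).
\]

Now let $K>K_{0}M^{2}$ and $\tau\triangleq K^{-3/2}\le M^{-2}$. Consider an interval $J\subset I$ of length at most $\tau$ with left endpoint $s_{0}$. For $s\in J$,
\[
\|g_{K}(s)-e^{i(s-s_{0})\Delta}g_{K}(s_{0})\|_{L^{2}}\le(1+\tau K^{2})\operatorname{osc}_{K}(g)\lesssim K^{-1/2+2\kappa}\tn{g}.
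\]
The integral of $e^{i(s-s_{0})\Delta}g_{K}(s_{0})$ over $J$ has $L^{2}$-norm $O(K^{-2}\tn{g})$, and $K^{-2}=\tau K^{-1/2}$. Hence
\[
\Big\|\int_{J}g_{K}\,ds\Big\|_{L^{2}}\lesssim\tau K^{-1/2+2\kappa}\tn{g}.
\]
We freeze $\mathcal{O}_{K}$ at $s_{0}$ and use \eqref{op} with $M^{2}\tau+(K\tau)^{1/4}\le2K^{-1/8}$. This gives
\[
\Big\|\int_{J}\mathcal{O}_{K}g_{K}\,ds\Big\|_{L^{2}}\lesssim\tau RMK^{\kappa-1/8}\tn{g}.
\]
The interval $I$ splits into at most $2M^{-2}/\tau$ such intervals. Summing over them and over $K$, we arrive at
\[
\tn{g}\lesssim RK_{0}^{\kappa}\|g\|_{C_{t}L^{2}}+\|h\|_{C_{t}H^{-1-2\kappa}}+RK_{0}^{-1/10}\tn{g}.
\]
The last term is absorbed by taking $K_{0}$ comparable to a large multiple of $R^{10}$.
\end{proof}

We can now show that finitely many ion modes determine a solution, with constants that are polynomial in its size.

\begin{proposition}\label{prop:diff}
For $j=1,2$, let $(u_{j},w_{j})$ be a solution on $[0,t]$ with driver $\bY_{j}$ and force $F_{j}$, satisfying \eqref{R}. Put $\eta\triangleq\|\bY_{1}-\bY_{2}\|$, $\tilde w=(\tilde m,\tilde y)\triangleq w_{1}-w_{2}$, $\tilde F\triangleq F_{1}-F_{2}$, and
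\[
\cD(s)\triangleq\|u_{1}-u_{2}\|_{C_{s}L^{2}}+\|\tilde w\|_{C_{s}H^{-1/2}}.
\]
There is $C_{*}=C_{*}(T,A,\gamma)$ such that, for all $K\ge C_{*}R^{32}$,
\begin{equation}\label{det}
\cD(t)\lesssim\cD(0)+R^{2}\eta^{1/4}+\|(1-\Pi_{K})\tilde F\|_{C_{t}H^{-1/2}}+K^{2}R\|\Pi_{K}\tilde w\|_{C_{t}H^{-1/2}}.
\end{equation}
Moreover,
\begin{equation}\label{stab}
\cD(t)\le C(R)\big(\cD(0)+\eta^{1/4}+\|\tilde F\|_{C_{t}H^{-1/2}}\big).
\end{equation}
In particular, a solution is determined by its driver, force, and initial data.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:diff}]
In this proof the subscripts $1,2$ label the two solutions. Note that $\eta\le2A$. Let
\[
g\triangleq\phi_{1}-\phi_{2},\qquad D\triangleq\cD(t)+\eta R,\qquad D_{\mathrm{lo}}\triangleq\|\Pi_{K}\tilde w\|_{C_{t}H^{-1/2}}.
\]
At each time, $\|g\|_{L^{2}}+\eta R$ is comparable to $\|u_{1}-u_{2}\|_{L^{2}}+\eta R$. We have $\cL g=\cB_{1}g+h$ with
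\[
h=2\dv(\phi_{2}\nabla(Y_{1}-Y_{2}))+(q_{1}-q_{2})\phi_{2}.
\]
Lemma \ref{lem:prod} gives $\|h\|_{C_{t}H^{-1-2\kappa}}\lesssim RD$, so that $\tn{g}\lesssim R^{2}D$ by Proposition \ref{prop:struct}(2). Propositions \ref{prop:tri} and \ref{prop:struct}(1) now show that, for $j=1,2$, $s\le t$ and $\Pi_{K}a=0$,
\begin{equation}\label{tri}
\Big|\int_{0}^{s}\!\!\int_{\T}av_{j}\bar g\Big|\lesssim K^{-1/8}R^{4}D\big(\|a\|_{C_{s}H^{-1/2}}+\|\partial_{t}a\|_{C_{s}H^{-3/2}}\big).
\end{equation}

\emph{The Schr\"odinger component.} By \eqref{moll}, $g^{\Lambda}\triangleq S_{\Lambda}g$ solves
\[
\cL g^{\Lambda}=2\dv(g^{\Lambda}\nabla Y_{1}^{\Lambda})+q_{1}^{\Lambda}g^{\Lambda}+(S_{\Lambda}\tilde m)\phi_{2}^{\Lambda}+h^{\Lambda},
\]
where $\|h^{\Lambda}\|_{H^{-1}}\lesssim\eta R\Lambda^{\kappa}+R^{2}\Lambda^{-1+4\kappa}$. Since $q_{1}^{\Lambda}-i\partial_{t}Y_{1}^{\Lambda}$ is real, \eqref{gaugeb} gives
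\[
\frac{d}{dt}\|e^{-Y_{1}^{\Lambda}}g^{\Lambda}\|_{L^{2}}^{2}=2\Im\int_{\T}(S_{\Lambda}\tilde m)v_{1}^{\Lambda}\overline{g^{\Lambda}}+2\Im\int_{\T}h^{\Lambda}e^{-2Y_{1}^{\Lambda}}\overline{g^{\Lambda}}.
\]
Here we used $\Im(\phi_{2}^{\Lambda}\overline{g^{\Lambda}})=\Im(\phi_{1}^{\Lambda}\overline{g^{\Lambda}})$. In the last integral, $\|e^{-2Y_{1}^{\Lambda}}g^{\Lambda}\|_{H^{1}}\lesssim R\Lambda^{2\kappa}$.

The functions $v_{1},v_{1}^{\Lambda},g,g^{\Lambda}$ are $O(R)$ in $H^{1-2\kappa}$, and by interpolation
\[
\|\tilde m-S_{\Lambda}\tilde m\|_{H^{-1/2-\kappa}}+\|v_{1}-v_{1}^{\Lambda}\|_{H^{1/4}}+\|g-g^{\Lambda}\|_{H^{1/4}}\lesssim R\Lambda^{-1/2}.
\]
By Lemma \ref{lem:prod}, removing $\Lambda$ from the first integral thus costs $O(R^{3}\Lambda^{-1/2})$. We obtain
\[
\|g(s)\|_{L^{2}}^{2}\lesssim\|g(0)\|_{L^{2}}^{2}+\Big|\int_{0}^{s}\!\!\int_{\T}\tilde mv_{1}\bar g\Big|+R^{3}(\Lambda^{-1/2}+\eta\Lambda^{1/2}).
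\]
Take $\Lambda$ comparable to $1/\eta$, or let $\Lambda\to\infty$ if $\eta=0$. Apply \eqref{tri} to $a=(1-\Pi_{K})\tilde m$, recalling that $\partial_{t}\tilde m=-\dv\tilde y$, and use $\|\Pi_{K}\tilde m\|_{L^{\infty}}\lesssim K^{2}D_{\mathrm{lo}}$ for the low modes. The result is
\begin{equation}\label{du}
\|u_{1}-u_{2}\|_{C_{t}L^{2}}^{2}\lesssim\cD(0)^{2}+R^{3}\eta^{1/2}+K^{-1/8}R^{4}D^{2}+K^{2}RD_{\mathrm{lo}}D.
\end{equation}

\emph{The ion component.} We have
\[
|u_{1}|^{2}-|u_{2}|^{2}=\Re\big((v_{1}+v_{2})\bar g\big)+(e^{-2Y_{1}}-e^{-2Y_{2}})\Re(\phi_{1}\bar\phi_{2}),
\]
and the last term is $O(\eta R^{2})$ in $H^{1/2}$. The semigroup $\mathcal{W}(s)$ of the linear part of \eqref{Sb} is a Fourier multiplier and a contraction on every Sobolev space.

We test Duhamel's formula for $\tilde w(s)$ against a real $\psi$ with $\|\psi\|_{H^{1/2}}\le1$ and $\Pi_{K}\psi=0$. The nonlinear term becomes $\int_{0}^{s}\int_{\T}a(|u_{1}|^{2}-|u_{2}|^{2})$, where $a(s')$ is the divergence of the vector component of $\mathcal{W}(s-s')^{*}\psi$. This $a$ satisfies $\Pi_{K}a=0$ and $\|a\|_{H^{-1/2}}+\|\partial_{t}a\|_{H^{-3/2}}\lesssim1$. By \eqref{tri},
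\begin{equation}\label{dw}
\|\tilde w\|_{C_{t}H^{-1/2}}\lesssim D_{\mathrm{lo}}+\cD(0)+\eta R^{2}+\|(1-\Pi_{K})\tilde F\|_{C_{t}H^{-1/2}}+K^{-1/8}R^{4}D.
\end{equation}

Now $K^{-1/8}R^{4}\le C_{*}^{-1/8}$. We add the square root of \eqref{du} to \eqref{dw}, take $C_{*}$ large, and use Young's inequality to absorb the terms containing $D$. This proves \eqref{det}.

Finally, fix $K$ comparable to $C_{*}R^{32}$. Duhamel's formula and Bernstein's inequality give
\[
\|\Pi_{K}\tilde w(s)\|_{H^{-1/2}}\lesssim\cD(0)+\|\tilde F\|_{C_{t}H^{-1/2}}+K^{2}R\int_{0}^{s}\cD(s')\,ds'.
\]
Inserting this in \eqref{det} on $[0,s]$ and applying Gronwall's inequality proves \eqref{stab}.
\end{proof}

We turn to the a priori bounds. Fix a bounded set $\mathcal{K}\subset\cX$ of initial data, $r\in(0,1]$, and $\beta_{*}<\|Q\|$. Implicit constants may now depend on these as well.

\begin{define}\label{def:N}
Fix an $A$-admissible sequence and $(u^{\mathrm{in}},w^{\mathrm{in}})\in\mathcal{K}$. Given an $\mathbb{R}^{2}$-valued $f=\Pi_{N}f\in C_{t}L^{2}$, the \emph{$N$-solution with force $f$} is the solution on $[0,t]$ of \eqref{ZNa} and
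\begin{equation}\label{Gal}
\partial_{t}m+\dv y=0,\qquad\partial_{t}y+\gamma y+\nabla m=-\nabla\Pi_{N}|u|^{2}+f,
\end{equation}
with $(u,w)(0)=\Pi_{N}(u^{\mathrm{in}},w^{\mathrm{in}})$. It is \emph{of class $(B,\beta)$} if $\|f\|_{L^{2}}\le B$ and $\fM_{r}(u)\le\beta$ throughout $[0,t]$.
\end{define}

This problem is locally well-posed in $L^{2}\times\Pi_{N}L^{2}$ by the contraction principle. The norm $\|u\|_{L^{2}}$ is conserved, so $w$ grows at most linearly and the solution exists on all of $[0,t]$. The potential is a trigonometric polynomial, so $(u,w)\in C^{1}_{t}C^{\infty}$.

An $N$-solution is a solution in the sense of Definition \ref{def:sol}, with driver $\bY_{N}$ and force $F=f+\nabla(1-\Pi_{N})|u|^{2}$. Under \eqref{R}, Lemma \ref{lem:prod} gives
\begin{equation}\label{tail}
\|\nabla(1-\Pi_{N})|u|^{2}\|_{C_{t}H^{-1/2}}\lesssim R^{2}N^{-1/4}.
\end{equation}

\begin{proposition}\label{prop:energy}
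For an $N$-solution of class $(B,\beta_{*})$ on $[0,t]$, let
\[
E\triangleq\|u\|_{H^{1}}^{2}+\|w\|_{L^{2}}^{2}+\ell^{6}+B^{2}.
\]
There is $C_{0}$, depending only on $T,A,\gamma,\mathcal{K},r,\beta_{*}$, such that for $0\le s'\le s\le t$,
\begin{subequations}
\begin{align}
E(s)&\le C_{0}(eN)^{C_{0}(s-s')}E(s'),\label{E1}\\
E(s)&\le C_{0}e^{C_{0}\ell^{1/2}}\big(E(0)+\ell^{2}\|u\|_{C_{t}L^{4}}^{4}\big).\label{E2}
\end{align}
\end{subequations}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
We write $Y$ for $Y_{N}$ and use a dot for $\partial_{t}$. Put $\rho\triangleq e^{2Y}$ and $v\triangleq e^{-Y}u$, so that $|u|^{2}=\rho|v|^{2}$. Summing \eqref{H2} over the $O(\ell)$ values $M\le N$ shows that $\nabla Y,\dot Y,\nabla\rho,\dot\rho$ are $O(\ell^{3/2})$ in $L^{\infty}$. Hence $\|Z_{N}\|_{L^{\infty}}\lesssim\ell^{3}\le E^{1/2}$, and
\[
\|v\|_{L^{2}}\lesssim1,\qquad\|v\|_{H^{1}}\lesssim E^{1/2},\qquad\|v\|_{L^{4}}\lesssim\|u\|_{L^{4}}\lesssim E^{1/4}.
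\]
By \eqref{gaugec},
\begin{equation}\label{veq}
\cL v=mv+h,\qquad h\triangleq-2\nabla Y\cdot\nabla v-(i\dot Y+Z_{N})v,\qquad\|h\|_{L^{2}}\lesssim\ell^{3/2}E^{1/2}.
\end{equation}

\emph{Step 1: the Hamiltonian.} Let $\mu(t)=O(\ell^{3})$ be the spatial mean of $|\nabla Y|^{2}$, and set
\[
\mathcal{H}\triangleq\int_{\T}|\nabla u|^{2}+(\Delta Y+\mu+m)|u|^{2}+\tfrac12|w|^{2}.
\]
Since $\Pi_{N}y=y$ and $\|u\|_{L^{2}}$ is constant, the cancellation of Remark \ref{rem:energy} gives
\[
\dot{\mathcal{H}}=\int_{\T}(\Delta\dot Y+\dot\mu)|u|^{2}-\gamma\|y\|_{L^{2}}^{2}+\int_{\T}f\cdot y.
\]
The last term is $O(E)$. Integration by parts shows that the first term equals
\[
\int_{\T}\nabla\Delta^{-1}\partial_{t}|\nabla Y|^{2}\cdot\nabla|u|^{2}+\int_{\T}\dot Y\nabla\rho\cdot\nabla|v|^{2}-\int_{\T}\nabla(\rho\dot Y)\cdot\nabla|v|^{2}.
\]
Both $\nabla|u|^{2}$ and $\nabla|v|^{2}$ are $O(E^{1/2})$ in $L^{1}$. By \eqref{H3}, the first two integrals are thus $O(\ell^{3}E^{1/2})=O(E)$.

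For the third integral define, for $M\le N$,
\[
b_{M}(s)\triangleq M^{2}\int_{s}^{s+M^{-2}}P_{M}\dot Y\,ds',\qquad G_{M}\triangleq(S_{M/16}\rho)\,b_{M},\qquad W_{M}\triangleq\Delta G_{M}.
\]
By \eqref{H2}, the functions $b_{M}$, $M(b_{M}-P_{M}\dot Y)$ and $M^{-1}\dot b_{M}$ are $O(\ell^{1/2})$ in $L^{\infty}$. The function $W_{M}$ vanishes for $M<16$. Otherwise its frequencies lie in $\{\frac38M\le|k|\le\frac{17}{8}M\}$, and
\begin{equation}\label{W}
\|W_{M}\|_{L^{\infty}}\lesssim\ell^{1/2}M^{2},\qquad\|\dot W_{M}\|_{L^{\infty}}\lesssim\ell^{2}M^{3}.
\end{equation}
Furthermore,
\[
\rho\dot Y-\sum_{M\le N}G_{M}=\sum_{M\le N}\Big[(\rho-S_{M/16}\rho)P_{M}\dot Y+(S_{M/16}\rho)(P_{M}\dot Y-b_{M})\Big].
\]
Because $\|\rho-S_{M/16}\rho\|_{L^{\infty}}\lesssim M^{-1}\ell^{3/2}$, each summand has gradient $O(\ell^{2})$ in $L^{\infty}$. The sum therefore contributes $O(\ell^{3}E^{1/2})$ again, and
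\begin{equation}\label{Hdot}
\dot{\mathcal{H}}\le\sum_{M}\int_{\T}W_{M}|v|^{2}+CE.
\end{equation}
In the rest of the proof, sums run over $16\le M\le N$.

\emph{Step 2: the correction.} Let $v_{M}\triangleq S_{M/16}v$. The frequencies of $|v_{M}|^{2}$ are at most $M/4$, so $\int W_{M}|v_{M}|^{2}=0$ and
\[
\int_{\T}W_{M}|v|^{2}=\int_{\T}W_{M}|v-v_{M}|^{2}+2\Re\int_{\T}W_{M}v_{M}\bar v.
\]
By \eqref{W}, the first terms on the right sum to at most
\begin{equation}\label{hh}
C\ell^{1/2}\sum_{M}M^{2}\|v-v_{M}\|_{L^{2}}^{2}\lesssim\ell^{1/2}E.
\end{equation}
To treat the second terms, let
\[
\Phi_{M}\triangleq\Delta^{-1}(W_{M}v_{M}),\qquad\Phi\triangleq\sum_{M}\Phi_{M}.
\]
The frequencies of $\Phi_{M}$ lie in $\{\frac14M\le|k|\le\frac94M\}$, so $\|\Phi_{M}\|_{L^{p}}\lesssim\ell^{1/2}\|v\|_{L^{p}}$. The Littlewood--Paley inequality gives
\begin{equation}\label{Phi}
\|\Phi\|_{L^{p}}\lesssim\Big(\sum_{M}\|\Phi_{M}\|_{L^{p}}^{2}\Big)^{1/2}\lesssim\ell\|v\|_{L^{p}},\qquad p\in\{2,4\}.
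\end{equation}
By \eqref{veq} we have $\cL\Phi_{M}=W_{M}v_{M}+\Psi_{M}$, where
\[
\Psi_{M}\triangleq\Delta^{-1}\big(i\dot W_{M}v_{M}+W_{M}S_{M/16}(-\Delta v+mv+h)\big).
\]
Since $\int(\cL\Phi\,\bar v-\Phi\,\overline{\cL v})=i\frac{d}{dt}\int\Phi\bar v$, it follows that
\begin{equation}\label{nf}
\sum_{M}\Re\int_{\T}W_{M}v_{M}\bar v=-\frac{d}{dt}\Im\int_{\T}\Phi\bar v+\Re\int_{\T}\Phi\,\overline{(mv+h)}-\sum_{M}\Re\int_{\T}\Psi_{M}\bar v.
\end{equation}
By \eqref{veq} and \eqref{Phi}, the middle term is $O(\ell\|u\|_{L^{4}}^{2}E^{1/2}+E)$.

In the last term we may replace $v$ by $\tilde v_{M}\triangleq(S_{4M}-S_{M/8})v$. Then \eqref{W} gives
\begin{align*}
\Big|\int_{\T}\Psi_{M}\bar v\Big|\lesssim{}&\ell^{2}M\|\tilde v_{M}\|_{L^{2}}+\ell^{1/2}\|\Delta v_{M}\|_{L^{2}}\|\tilde v_{M}\|_{L^{2}}\\
&+\ell^{1/2}\|mv\|_{L^{4/3}}\|\tilde v_{M}\|_{L^{4}}+\ell^{1/2}\|h\|_{L^{2}}\|\tilde v_{M}\|_{L^{2}}.
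\end{align*}
We sum these four terms over $M$. The first and fourth sums are $O(\ell^{3}E^{1/2})$. The second is $O(\ell^{1/2}E)$ by the Cauchy--Schwarz inequality, because $\sum M^{-2}\|\Delta v_{M}\|_{L^{2}}^{2}$ and $\sum M^{2}\|\tilde v_{M}\|_{L^{2}}^{2}$ are both $O(E)$. The third is also $O(\ell^{1/2}E)$, because $\|mv\|_{L^{4/3}}\lesssim E^{3/4}$ and
\[
\sum_{M}\|\tilde v_{M}\|_{L^{4}}\lesssim\sum_{M}M^{1/2}\min\{1,M^{-1}E^{1/2}\}\lesssim E^{1/4}.
\]

\emph{Step 3: conclusion.} Let
\[
\mathcal{E}\triangleq\mathcal{H}+2\Im\int_{\T}\Phi\bar v+C\ell^{6}+B^{2}.
\]
We have $|\int\Delta Y|u|^{2}|\lesssim\ell^{3/2}\|\nabla u\|_{L^{2}}$ and $|\int\Phi\bar v|\lesssim\ell$. By Lemma \ref{lem:coer}, $\mathcal{E}$ is therefore comparable to $E$ if $C$ is large. Combining \eqref{Hdot}, \eqref{hh} and \eqref{nf}, we get
\[
\dot{\mathcal{E}}\le C\ell^{1/2}\mathcal{E}+C\ell\|u\|_{L^{4}}^{2}\mathcal{E}^{1/2}.
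\]
The right side is at most $C\ell\mathcal{E}$, which gives \eqref{E1}. It is also at most $C\ell^{1/2}\mathcal{E}+C\ell^{2}\|u\|_{L^{4}}^{4}$, which gives \eqref{E2}.
\end{proof}

For $t\le T$ and $\beta\le\beta_{*}$, let $\cR_{N}(t;B,\beta)$ be the supremum of
\[
1+\|u\|_{C_{s}H^{1}}+\|w\|_{C_{s}L^{2}}
\]
over all $A$-admissible sequences, all data in $\mathcal{K}$, all $s\in[0,t]$, and all $N$-solutions of class $(B,\beta)$ on $[0,s]$. If there is no such solution, we set it equal to $1$. Fix
\[
\alpha\triangleq\kappa/16,\qquad\nu_{0}\triangleq\alpha/300.
\]

\begin{proposition}\label{prop:shadow}
Let $\beta<\beta'\le\beta_{*}$ and $0<\nu\le\nu_{0}$. Suppose that
\[
\cR_{N}(t;B+1,\beta')\le C_{1}N^{\nu}\qquad\text{for all }N.
\]
Then for each $\delta\in(2\nu/\alpha,1]$, every $N$-solution of class $(B,\beta)$ on $[0,s]\subset[0,t]$ satisfies
\[
\|u\|_{C_{s}H^{1-\delta}}+\|w\|_{C_{s}H^{-\delta/2}}\le C(C_{1},B,\beta'-\beta,\nu,\delta).
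\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:shadow}]
\emph{Step 1: halving the cutoff.} We claim that there is $N_{0}=N_{0}(C_{1},B)$ with the following property for $N\ge N_{0}$. Let $(u,w)$ be a $2N$-solution on $[0,s]$ with force $f$, of class $(B+1-N^{-\alpha/2},\beta'-N^{-\alpha/2})$. Then there is an $N$-solution $(u',w')$ on $[0,s]$, for the same sequence and data and with some force $f'$, such that
\begin{equation}\label{Theta}
\Theta(s)\triangleq\|u-u'\|_{C_{s}L^{2}}+\|w-w'\|_{C_{s}H^{-1/2}}+\|f'-\Pi_{N}f\|_{C_{s}L^{2}}\le N^{-\alpha/2}.
\end{equation}

Choose $K$ with $N^{\alpha/8}\le K<2N^{\alpha/8}$. Define $(u',w')$ by solving \eqref{ZNa} and \eqref{Gal} with the feedback force
\[
f'\triangleq\Pi_{N}f+\nabla\Pi_{K}(|u'|^{2}-|u|^{2}).
\]
This problem is solvable on $[0,s]$ by the argument given after Definition \ref{def:N}. The functions $\Pi_{K}w'$ and $\Pi_{K}w$ have the same initial value and solve the same linear system, whose source is $\Pi_{K}(f-\nabla|u|^{2})$. Thus
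\begin{equation}\label{slave}
\Pi_{K}w'=\Pi_{K}w.
\end{equation}
Bernstein's inequality gives $\|f'-\Pi_{N}f\|_{L^{2}}\lesssim K^{2}\|u-u'\|_{L^{2}}$. Since the data lie in $\mathcal{K}$, the two initial values differ by $O(N^{-1/4})$ in $L^{2}\times H^{-1/2}$. Hence $\Theta(0)\le\frac12N^{-\alpha/2}$ for large $N$.

Suppose that $\Theta(s')\le N^{-\alpha/2}$ for some $s'\le s$. Since $\fM_{r}$ is $1$-Lipschitz on $L^{2}$, both solutions are of class $(B+1,\beta')$ on $[0,s']$. They therefore satisfy \eqref{R} there with $R=C_{1}(2N)^{\nu_{0}}$. Because $32\nu_{0}<\alpha/8$, we have $K\ge C_{*}R^{32}$ for large $N$, and \eqref{det} applies.

The last term of \eqref{det} vanishes by \eqref{slave}, and $\eta^{1/4}\lesssim N^{-\alpha}$ by \eqref{H1}. The force term is $O(R^{2}N^{-1/4}+(B+1)N^{-1/2})$, by \eqref{tail} and the identity $(1-\Pi_{K})(f-f')=(1-\Pi_{N})f$. Consequently, for large $N$,
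\[
\Theta(s')\le CK^{2}(R^{2}+B)N^{-\alpha}\le C(C_{1},B)N^{\alpha/4+2\nu_{0}-\alpha}\le\tfrac12N^{-\alpha/2}.
\]
As $\Theta$ is continuous, \eqref{Theta} follows.

\emph{Step 2: telescoping.} Increase $N_{0}$ so that
\[
\sum_{N\ge N_{0}}N^{-\alpha/2}\le\min\{1,\beta'-\beta\}.
\]
For cutoffs at most $N_{0}$, the conclusion is immediate from the hypothesis. Start from an $N_{1}$-solution of class $(B,\beta)$ with $N_{1}>N_{0}$, and apply Step 1 repeatedly. The step from $2N$ to $N$ increases each parameter of the class by at most $N^{-\alpha/2}$, so the hypothesis of Step 1 holds at every stage.

We obtain $N$-solutions $(u^{(N)},w^{(N)})$ of class $(B+1,\beta')$ for $N_{0}\le N\le N_{1}$, where the one with $N=N_{1}$ is the given solution. Interpolating between \eqref{Theta} and the hypothesis gives
\[
\|u^{(2N)}-u^{(N)}\|_{C_{s}H^{1-\delta}}+\|w^{(2N)}-w^{(N)}\|_{C_{s}H^{-\delta/2}}\lesssim C_{1}N^{\nu-\alpha\delta/2}.
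\]
This is summable in $N$, and $(u^{(N_{0})},w^{(N_{0})})$ is bounded in $H^{1}\times L^{2}$ by $C_{1}N_{0}^{\nu}$.
\end{proof}

\begin{proposition}\label{prop:unif}
Let $B\ge0$, $\beta<\beta_{*}$ and $\delta>0$. All $N$-solutions of class $(B,\beta)$ on intervals $[0,s]\subset[0,T]$ are bounded in $C_{s}(H^{1-\delta}\times H^{-\delta})$. The bound is uniform in $N$, $s$, the $A$-admissible sequence, and the data in $\mathcal{K}$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:unif}]
Call $t\in[0,T]$ \emph{good} if
\[
\sup_{N}N^{-\nu}\cR_{N}(t;B,\beta)<\infty\qquad\text{for all }\nu>0,\ B\ge0,\ \beta<\beta_{*}.
\]
The time $0$ is good because $\mathcal{K}$ is bounded in $\cX$.

Suppose that $t$ is good, and let $t'\triangleq\min\{t+\nu_{0}/C_{0},T\}$. Using goodness with $\nu=\nu_{0}/2$ and then \eqref{E1}, we find
\[
\sup_{N}N^{-\nu_{0}}\cR_{N}(t';B,\beta)<\infty\qquad\text{for all }B\ge0,\ \beta<\beta_{*}.
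\]
Apply Proposition \ref{prop:shadow} with $\nu=\nu_{0}$, $\delta=\frac12$ and $\beta'=\frac12(\beta+\beta_{*})$. Since $H^{1/2}\subset L^{4}$, it bounds $\|u\|_{L^{4}}$ up to time $t'$ in each class $(B,\beta)$, uniformly in $N$. Now \eqref{E2} shows that $t'$ is good.

The step $\nu_{0}/C_{0}$ does not depend on $t$, $B$ or $\beta$, so $T$ is good. Proposition \ref{prop:shadow} with $\nu$ arbitrarily small completes the proof.
\end{proof}

We now fix $\omega\notin\mathcal{N}$, the sequence \eqref{YZ}, and $(u^{\mathrm{in}},w^{\mathrm{in}})\in\cX$. For $L\le N$, let $(u_{L,N},w_{L,N})$ be the $N$-solution on $[0,T]$ with $f=0$ for the sequence stopped at $L$. Its driver is $\bY_{L}$.

\begin{proposition}\label{prop:cont}
Let $r\in(0,1]$ and $\beta_{0}<\|Q\|$. There is $\tau>0$ with the following property. Let $t_{0}\in[0,T]$ and $t_{1}\triangleq\min\{t_{0}+\tau,T\}$. Suppose that $(u,w)$ is a solution of the renormalized system on $[0,t_{0}]$ with the given data, and that $\fM_{r}(u)\le\beta_{0}$ on $[0,t_{0}]$. (For $t_{0}=0$ this only means $\fM_{r}(u^{\mathrm{in}})\le\beta_{0}$.) Then:
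\begin{enumerate}
\item $(u,w)$ extends to a solution on $[0,t_{1}]$, and $(u_{L,N},w_{L,N})\to(u,w)$ in $C_{t_{1}}\cX$ as $L\to\infty$, uniformly in $N\ge L$;
\item for each large $L$, $(u_{L,N},w_{L,N})$ converges in $C_{t_{1}}\cX$ as $N\to\infty$ to a solution with driver $\bY_{L}$ and force zero.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:cont}]
Choose $\beta_{0}<\beta<\beta_{*}<\|Q\|$. For large $N$ we have $\fM_{r}(\Pi_{N}u^{\mathrm{in}})<\beta$. Let $[0,t_{L,N}]$ be the largest such subinterval of $[0,T]$ on which $\fM_{r}(u_{L,N})\le\beta$. On these intervals, Proposition \ref{prop:unif} bounds $(u_{L,N},w_{L,N})$ in $\cX$ uniformly in $L$ and $N$.

By \eqref{Sa}, $\partial_{t}(e^{Y_{L}}u_{L,N})$ is then bounded in $H^{-2}$. By interpolation, $e^{Y_{L}}u_{L,N}$ is uniformly H\"older continuous in time with values in $L^{2}$. Likewise $Y_{L}$ is uniformly H\"older continuous in time with values in $L^{\infty}$. Hence there is $\tau>0$, independent of $L$, $N$ and $t_{0}$, such that $u_{L,N}$ moves by at most $\frac13(\beta-\beta_{0})$ in $L^{2}$ on any subinterval of $[0,t_{L,N}]$ of length at most $\tau$.

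By \eqref{stab}, \eqref{H1} and \eqref{tail}, we have $\|u_{L,N}-u\|_{L^{2}}\le\frac13(\beta-\beta_{0})$ on $[0,t_{0}\wedge t_{L,N}]$ for all large $L$ and all $N\ge L$. It follows that $\fM_{r}(u_{L,N})<\beta$ on $[0,t_{1}\wedge t_{L,N}]$. By continuity and maximality, $t_{L,N}\ge t_{1}$.

The same three estimates now show that the family is Cauchy in $C_{t_{1}}(L^{2}\times H^{-1/2})$, both as $L\to\infty$ with $N\ge L$ arbitrary, and as $N\to\infty$ with $L$ large and fixed. By interpolation with the uniform bounds, it is Cauchy in $C_{t_{1}}\cX$. Lemma \ref{lem:prod} allows us to pass to the limit in \eqref{S}. In the first case the limit extends $(u,w)$, by the uniqueness in Proposition \ref{prop:diff}.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm1}]
Let $T^{\max}$ be the supremum of the times $t$ for which a solution exists on $[0,t]$. By Proposition \ref{prop:diff}, these solutions are restrictions of one another.

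For a solution on $[0,t_{0}]$, including the case $t_{0}=0$, the set $u([0,t_{0}])$ is compact in $L^{2}$. Hence
\begin{equation}\label{small}
\sup_{[0,t_{0}]}\fM_{r}(u)\to0\qquad\text{as }r\to0.
\end{equation}
Proposition \ref{prop:cont} therefore applies with $T=t_{0}+1$ and $r$ small. It shows that $t_{0}<T^{\max}$, so in particular $T^{\max}>0$. It also shows that the solution belongs to $C_{t_{0}}\cX$ and conserves $\|u\|_{L^{2}}$. This proves (1).

Suppose that $T^{\max}<\infty$ and that (2) fails for some $r$. By \eqref{small}, after decreasing $r$ we have $\beta_{0}\triangleq\sup_{t<T^{\max}}\fM_{r}(u(t))<\|Q\|$. Apply Proposition \ref{prop:cont} with $T=T^{\max}+1$ and $T^{\max}-\tau<t_{0}<T^{\max}$. This extends the solution beyond $T^{\max}$, a contradiction. Finally, (3) follows from (2) because $\fM_{r}(u(t))\le\|u^{\mathrm{in}}\|_{L^{2}}$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec:5}

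Let $T<T^{\max}$. By \eqref{small}, Proposition \ref{prop:cont} applies with $t_{0}=t_{1}=T$. For large $L$, its part (2) gives a solution $\lim_{N\to\infty}(u_{L,N},w_{L,N})\in C_{T}\cX$ of \eqref{ZN} with cutoff $L$ and data $(u^{\mathrm{in}},w^{\mathrm{in}})$. This solution is unique by Proposition \ref{prop:diff}. It converges to $(u,w)$ as $L\to\infty$, because the convergence in part (1) is uniform in $N$. This proves the first assertion.

For the second, consider a sequence of data that converges in $\cX$ within the stated set. Together with its limit it forms a bounded set $\mathcal{K}$, on which $\|u^{\mathrm{in}}\|_{L^{2}}\le\beta$ for some $\beta<\|Q\|$. By conservation of mass, all the corresponding $(u_{L,N},w_{L,N})$ are of class $(0,\beta)$ on $[0,T]$. Proposition \ref{prop:unif} bounds them in $C_{T}\cX$ uniformly over $\mathcal{K}$, and the bounds pass to their limits. Estimate \eqref{stab} then gives convergence of the solutions in $C_{T}(L^{2}\times H^{-1/2})$, and interpolation gives convergence in $C_{T}\cX$. \qed

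\section{Appendix}

\subsection{Proof of Proposition \ref{prop:noise}}
It suffices to treat integer $T$. All times below lie in $[0,T+1]$, and constants may depend on $T,\gamma,\sigma,\theta$.

For $k\ne0$, the Fourier coefficient $\Xi_{k}$ of $(X,U)$ solves a linear equation driven by a Brownian motion. The matrix of this equation has norm $O(|k|)$ and generates a contraction semigroup. Duhamel's formula and It\^o's isometry give, for $\vartheta\in[0,1]$,
\begin{equation}\label{mode}
\mathbb{E}|\Xi_{k}(t)|^{2}\lesssim1,\qquad\mathbb{E}|\Xi_{k}(t+s)-\Xi_{k}(t)|^{2}\lesssim\min\{1,|k|^{2}s^{2}+s\}\lesssim(|k|s)^{\vartheta}.
\end{equation}
We have $\nabla Y_{N}=\Pi_{N}\nabla\Delta^{-1}X$ and $\partial_{t}Y_{N}=-\Pi_{N}\Delta^{-1}\dv U$. The Fourier coefficients of both fields are thus obtained from $\Xi_{k}$ by multipliers of size $|k|^{-1}$. In particular $Y_{N}$ is $C^{1}$ in time and $0\le c_{N}\lesssim\ell$.

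All fields below are homogeneous in space, so their distinct Fourier coefficients are uncorrelated. If $a$ and $b$ are centered, jointly Gaussian and jointly homogeneous, then Wick's theorem gives
\begin{equation}\label{wick}
\operatorname{Var}\widehat{ab}(p)\lesssim\sum_{k+k'=p}\mathbb{E}|\hat a(k)|^{2}\,\mathbb{E}|\hat b(k')|^{2}.
\end{equation}

\emph{Proof of \eqref{H1}.} Let $d_{N}\triangleq(\nabla Y_{2N}-\nabla Y_{N},\ \partial_{t}Y_{2N}-\partial_{t}Y_{N},\ Z_{2N}-Z_{N})$. Every term of its Fourier expansion contains a mode of frequency larger than $N$. In the second moments we may therefore insert the factor $(|k|/N)^{\kappa}$, where $k$ is the largest frequency involved. For $0\le\lambda\le1$ we have
\[
\sum_{k+k'=p,\ k,k'\neq0}\frac{\max(|k|,|k'|)^{\lambda}}{|k|^{2}|k'|^{2}}\lesssim(1+|p|)^{\lambda-2}\log(2+|p|).
\]
Together with \eqref{mode} and \eqref{wick}, this gives, for $0\le\vartheta\le\frac34$,
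\begin{align*}
\mathbb{E}|P_{M}d_{N}(t,x)|^{2}&\lesssim N^{-\kappa}M^{\kappa}\ell_{M},\\
\mathbb{E}|P_{M}(d_{N}(t+s)-d_{N}(t))(x)|^{2}&\lesssim N^{-\kappa}M^{\kappa+\vartheta}\ell_{M}\,s^{\vartheta}.
\end{align*}
Take $\vartheta=\frac{\kappa}{2}$ and $\vartheta=\frac12+\frac{\kappa}{2}$. Gaussian hypercontractivity \cite{J97}, the Besov embedding, and Kolmogorov's criterion give $\mathbb{E}\|\bY_{2N}-\bY_{N}\|\lesssim N^{-\kappa/2}$. The same argument shows that the first driver of the sequence has finite norm. Thus $\sum_{N}N^{\kappa/4}\|\bY_{2N}-\bY_{N}\|<\infty$ almost surely, and \eqref{H1} follows.

\emph{Proof of \eqref{H2} and \eqref{H3}.} We use the following observation. Let $G$ be a continuous random field on a fixed box of dimension at most four, belonging to the Wiener chaos of order $j\in\{1,2\}$. Suppose that
\begin{equation}\label{G}
\mathbb{E}|G(z)|^{2}\lesssim1,\qquad\mathbb{E}|G(z)-G(z')|^{2}\lesssim N^{C}|z-z'|.
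\end{equation}
Cover the box by $O(N^{4C})$ boxes of side $N^{-C}$. On each of them, hypercontractivity and Kolmogorov's chaining bound the $L^{p}(\Omega)$-norm of $\sup|G|$ by $O(p^{j/2})$ for large $p$. Markov's inequality with $p$ a large multiple of $\ell$ then gives
\[
\mathbb{P}\big(\sup|G|>C'\ell^{j/2}\big)\le N^{-1}.
\]

By \eqref{mode}, condition \eqref{G} holds with $j=1$, uniformly in $M\le N$, for the fields
\[
P_{M}(\nabla Y_{N},\partial_{t}Y_{N})(t,x)\quad\text{and}\quad MP_{M}\big(\partial_{t}Y_{N}(t+sM^{-2})-\partial_{t}Y_{N}(t)\big)(x),\quad s\in[0,1].
\]
By \eqref{wick}, each nonzero Fourier coefficient of $\partial_{t}|\nabla Y_{N}|^{2}=2\nabla Y_{N}\cdot\nabla\partial_{t}Y_{N}$ is centered and has variance $O(\sum_{0<|k|\le N}|k|^{-2})=O(\ell)$. Hence $\nabla\Delta^{-1}\partial_{t}|\nabla Y_{N}|^{2}$ has pointwise variance $O(\ell^{2})$, and after division by $\ell$ it satisfies \eqref{G} with $j=2$. In each case the increment bound in \eqref{G} follows from \eqref{mode} with $\vartheta=1$, since all frequencies are at most $2N$.

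For each $N$ there are $O(\ell_{N})$ fields to consider, and $\sum_{N}\ell_{N}N^{-1}<\infty$ because $N$ is dyadic. The Borel--Cantelli lemma gives \eqref{H2} and \eqref{H3}. \qed

\subsection{Proof of Lemma \ref{lem:comm}}
Let $(p,p_{1})$ be $(\infty,2)$ or $(2,1)$. Normalize $\|\phi\|_{H^{1-2\kappa}}=1$ and $\|P_{K}a\|_{L^{p}}\le K^{\kappa}$.

If $K\ge8\Lambda$, then $S_{\Lambda}P_{K}a=0$, and only frequencies of $\phi$ of size at least $K/4$ enter $S_{\Lambda}(\phi P_{K}a)$. Thus $\|C_{\Lambda}(\phi,P_{K}a)\|_{L^{p_{1}}}\lesssim K^{-1+3\kappa}$, and these terms sum to $O(\Lambda^{-1+3\kappa})$.

It remains to treat $a'\triangleq S_{4\Lambda}a$, which satisfies $\|a'\|_{L^{p}}\lesssim\Lambda^{\kappa}$. If $\varphi_{\Lambda}$ denotes the kernel of $S_{\Lambda}$ on $\mathbb{R}^{2}$, then
\[
C_{\Lambda}(\phi,a')(x)=\int_{\mathbb{R}^{2}}\varphi_{\Lambda}(z)\big(\phi(x-z)-S_{\Lambda}\phi(x)\big)a'(x-z)\,dz.
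\]
Since $\|\phi(\cdot-z)-S_{\Lambda}\phi\|_{L^{2}}\lesssim(|z|+\Lambda^{-1})^{1-2\kappa}$, Minkowski's and H\"older's inequalities give the result. \qed

\subsection{Proof of Lemma \ref{lem:coer}}
Weinstein's inequality \cite{W83} states that
\[
\|f\|_{L^{4}}^{4}\le2\|Q\|^{-2}\|f\|_{L^{2}}^{2}\|\nabla f\|_{L^{2}}^{2}\qquad\text{for all }f\in H^{1}(\mathbb{R}^{2}).
\]
Choose finitely many smooth real functions $\chi_{j}$ on $\T$, with supports of diameter at most $r$, such that $\sum_{j}\chi_{j}^{4}=1$. Applying the inequality to each $\chi_{j}u$, we obtain for every $\epsilon>0$
\[
\|u\|_{L^{4}}^{4}\le\frac{2(1+\epsilon)}{\|Q\|^{2}}\iint\sum_{j}\chi_{j}(x)^{2}\chi_{j}(x')^{2}\,|u(x')|^{2}|\nabla u(x)|^{2}\,dx'dx+C_{\epsilon}\|u\|_{L^{2}}^{4}.
\]
By the Cauchy--Schwarz inequality, the sum over $j$ is at most $1_{\{|x-x'|\le r\}}$. The double integral is therefore at most $\beta_{*}^{2}\|\nabla u\|_{L^{2}}^{2}$. Finally,
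\[
\int_{\T}m|u|^{2}\ge-\frac{1-\epsilon}{2}\|m\|_{L^{2}}^{2}-\frac{1}{2(1-\epsilon)}\|u\|_{L^{4}}^{4}.
\]
The lemma follows by choosing $\epsilon$ so that $(1+\epsilon)\beta_{*}^{2}<(1-\epsilon)\|Q\|^{2}$. \qed

\begin{thebibliography}{99}

\bibitem{BCD11} H. Bahouri, J.-Y. Chemin, and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BBD24} G. Barru\'e, A. de Bouard, and A. Debussche, \emph{From stochastic Zakharov system to multiplicative stochastic nonlinear Schr\"odinger equation}, arXiv:2409.14777, 2024.

\bibitem{BHHT09} I. Bejenaru, S. Herr, J. Holmer, and D. Tataru, \emph{On the 2D Zakharov system with $L^{2}$ Schr\"odinger data}, Nonlinearity, \textbf{22} (2009), pp. 1063--1089.

\bibitem{B94} J. Bourgain, \emph{On the Cauchy and invariant measure problem for the periodic Zakharov system}, Duke Math. J., \textbf{76} (1994), pp. 175--202.

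\bibitem{B98} J. Bourgain, \emph{Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity}, Int. Math. Res. Not. (1998), pp. 253--283.

\bibitem{BC96} J. Bourgain and J. Colliander, \emph{On wellposedness of the Zakharov system}, Int. Math. Res. Not. (1996), pp. 515--546.

\bibitem{CET94} P. Constantin, W. E, and E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys., \textbf{165} (1994), pp. 207--209.

\bibitem{DW18} A. Debussche and H. Weber, \emph{The Schr\"odinger equation with spatial white noise potential}, Electron. J. Probab., \textbf{23} (2018).

\bibitem{FP67} C. Foias and G. Prodi, \emph{Sur le comportement global des solutions non-stationnaires des \'equations de Navier--Stokes en dimension 2}, Rend. Sem. Mat. Univ. Padova, \textbf{39} (1967), pp. 1--34.

\bibitem{GTV97} J. Ginibre, Y. Tsutsumi, and G. Velo, \emph{On the Cauchy problem for the Zakharov system}, J. Funct. Anal., \textbf{151} (1997), pp. 384--436.

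\bibitem{GM94} L. Glangetas and F. Merle, \emph{Concentration properties of blow-up solutions and instability results for Zakharov equation in dimension two. Part II}, Comm. Math. Phys., \textbf{160} (1994), pp. 349--389.

\bibitem{GKOT22} M. Gubinelli, H. Koch, T. Oh, and L. Tolomeo, \emph{Global dynamics for the two-dimensional stochastic nonlinear wave equations}, Int. Math. Res. Not. (2022), pp. 16954--16999.

\bibitem{GN14} Z. Guo and K. Nakanishi, \emph{Small energy scattering for the Zakharov system with radial symmetry}, Int. Math. Res. Not. (2014), pp. 2327--2342.

\bibitem{HL15} M. Hairer and C. Labb\'e, \emph{A simple construction of the continuum parabolic Anderson model on $\mathbf{R}^{2}$}, Electron. Commun. Probab., \textbf{20} (2015).

\bibitem{HR24} M. Hairer and T. Rosati, \emph{Global existence for perturbations of the 2D stochastic Navier--Stokes equations with space-time white noise}, Ann. PDE, \textbf{10} (2024), Paper No. 3.

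\bibitem{HRSZ23} S. Herr, M. R\"ockner, M. Spitz, and D. Zhang, \emph{The three dimensional stochastic Zakharov system}, arXiv:2301.02089, 2023.

\bibitem{HRSZ24} S. Herr, M. R\"ockner, M. Spitz, and D. Zhang, \emph{The energy-critical stochastic Zakharov system}, arXiv:2410.05034, 2024.

\bibitem{J97} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{K13a} N. Kishimoto, \emph{Local well-posedness for the Zakharov system on the multidimensional torus}, J. Anal. Math., \textbf{119} (2013), pp. 213--253.

\bibitem{K13b} N. Kishimoto, \emph{Resonant decomposition and the $I$-method for the two-dimensional Zakharov system}, Discrete Contin. Dyn. Syst., \textbf{33} (2013), pp. 4095--4122.

\bibitem{KM13} N. Kishimoto and M. Maeda, \emph{Construction of blow-up solutions for Zakharov system on $\mathbb{T}^{2}$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, \textbf{30} (2013), pp. 791--824.

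\bibitem{OST24} T. Oh, K. Seong, and L. Tolomeo, \emph{A remark on Gibbs measures with log-correlated Gaussian fields}, Forum Math. Sigma, \textbf{12} (2024).

\bibitem{OT03} E. Olson and E. S. Titi, \emph{Determining modes for continuous data assimilation in 2D turbulence}, J. Stat. Phys., \textbf{113} (2003), pp. 799--840.

\bibitem{S21} K. Seong, \emph{Invariant Gibbs dynamics for the two-dimensional Zakharov--Yukawa system}, arXiv:2111.11195, 2021.

\bibitem{S88} C. D. Sogge, \emph{Concerning the $L^{p}$ norm of spectral clusters for second-order elliptic operators on compact manifolds}, J. Funct. Anal., \textbf{77} (1988), pp. 123--138.

\bibitem{SZZ26} M. Spitz, D. Zhang, and Z. Zhao, \emph{The stochastic Zakharov system in dimension $d\ge4$: local well-posedness and regularization by noise for scattering}, arXiv:2604.11787, 2026.

\bibitem{T15} Y. Tsutsumi, \emph{Global existence of $L^{2}$ solutions of the Zakharov equations with additive noises}, RIMS K\^oky\^uroku, no. 1971.

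\bibitem{TV20} N. Tzvetkov and N. Visciglia, \emph{Two dimensional nonlinear Schr\"odinger equation with spatial white noise potential and fourth order nonlinearity}, arXiv:2006.07957, 2020.

\bibitem{W26} J. Wang, \emph{Almost sharp global well-posedness and low-regularity blow-up for the two-dimensional periodic Zakharov system}, arXiv:2611.11048, 2026.

\bibitem{W83} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys., \textbf{87} (1983), pp. 567--576.

\bibitem{Z19} I. Zachhuber, \emph{Strichartz estimates and low-regularity solutions to multiplicative stochastic NLS}, arXiv:1911.01982, 2019.

\bibitem{Z72} V. E. Zakharov, \emph{Collapse of Langmuir waves}, Sov. Phys. JETP, \textbf{35} (1972), pp. 908--914.

\end{thebibliography}
\end{document}
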